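\documentclass[twoside,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{\textsc{Critical Exponents for Approximation in Fig\`a-Talamanca-Herz
Algebras and Non-commutative $L_q$ Spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $p$-weak amenability and the $p$-approximation property, which are
defined using the $p$-completely bounded multipliers of $A_p(G)$, depend on $p$,
and that every possible critical exponent occurs. In particular, there is a
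finitely generated group which is $p$-weakly amenable, with constant one, for
every $p\ne2$, but which fails the approximation property of Haagerup and Kraus.
For each $4\le q_0<\infty$, we also find a group for which $L_q(VN(G))$ has the
completely contractive approximation property when $q_0'\le q\le q_0$, and fails
even the operator space approximation property for all other $1<q<\infty$. Our
groups act freely on CAT(0) square complexes, and each property turns out to be
equivalent to the divergence of an explicit series.
\end{abstract}

\section{Introduction}

For a locally compact group $G$ and $1<p<\infty$, the Fig\`a-Talamanca-Herz
algebra $A_p(G)$ consists of the absolutely convergent sums of coefficients of
the regular representation on $L_p(G)$. By work of Leptin and Herz, it has a
bounded approximate identity exactly when $G$ is amenable, whatever the value of
$p$. When $p=2$, two much weaker properties arise by working inside the
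completely bounded multipliers: weak amenability (see \cite{CH}), and the
approximation property, or AP, of Haagerup and Kraus \cite{HK}.

In \cite{Daws}, Daws made $A_p(G)$ into a $p$-operator space, and identified its
$p$-completely bounded multipliers with the Schur multipliers of Herz. An, Lee
and Ruan \cite{ALR} used these multipliers to define $p$-weak amenability and
the $p$-AP, each of which follows from its classical counterpart. Vergara
\cite{Ver} showed that the $p$-AP is equivalent to the $p'$-AP, that it can only
become weaker as $p$ moves away from $2$, and that $SL(3,\mathbb R)$ fails it
for every $p$. It has remained unclear whether $p$ plays any role at all. As
Daws and Spronk point out in \cite[Section~3]{DS}, no group was known to have
the $p$-AP for some $p$ without having the AP. See \cite{Chung} for recent work
on these properties.

There is a parallel problem for the non-commutative $L_q$ spaces of the von
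Neumann algebra $VN(G)$ of a discrete group. Junge and Ruan \cite{JR} showed
that if $G$ has the AP, then $L_q(VN(G))$ has the operator space approximation
property, or OAP, for $1<q<\infty$. Lafforgue and de la Salle \cite{LS} showed
that for $G=SL(3,\mathbb Z)$ this fails when $q>4$ or $q<4/3$. The set of $q$
for which the OAP holds is an invariant of the von Neumann algebra. However, as
far as we know, there has been no example where the OAP is known to hold for
some $q\ne2$ and to fail for another.

In this paper, we shall settle both matters with one construction. Write
$\bar p=\max(p,p')$. To each increasing sequence $(r_N)$ of a suitable form we
attach a finitely generated group $G$. We prove in Theorem~\ref{thmA} that
\[ G\text{ has the $p$-AP}\iff G\text{ is $p$-weakly amenable}
\iff \sum_N r_N^{-1/\bar p}=\infty, \]
and in Theorem~\ref{thmB} that
\[ L_q(VN(G))\text{ has the OAP}\iff\sum_N r_N^{2/\bar q-1/2}=\infty. \]
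When these properties hold, they hold with constant one. By varying $(r_N)$, we
realise every half-line of exponents permitted by Vergara's results, and we
obtain a continuum of group von Neumann algebras which are distinguished by the
approximation properties of their $L_q$ spaces.

The groups are built by gluing together cones over expander graphs, in the
manner of graphical small cancellation. Expansion limits the speed at which a
multiplier can decay as we pass from one cone to the next. Summing these limits
is the method of \cite{LS}, and gives the negative results. Most of our work
goes into showing that a multiplier can actually decay at this speed.

\section{Multipliers}

All our groups are countable and discrete. A \emph{kernel} is a function
$k:I\times J\to\mathbb C$, and we write $\one[\,\cdot\,]$ for the indicator of a
condition. For $1<p<\infty$, let $\|k\|_{M(\ell_p)}$ be the norm of entrywise
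multiplication by $k$ on $\mc B(\ell_p(J),\ell_p(I))$. By
\cite[Theorems~5.11 and~8.2]{PisSim}, this is the infimum of
$\sup_x\|\beta(x)\|\sup_y\|\alpha(y)\|$ over all factorisations
$k(x,y)=\ip{\beta(x)}{\alpha(y)}$, where $\alpha$ takes values in an $L_p$
space, and $\beta$ in its dual. For $2\le q\le\infty$, let $\|k\|_{M(S_q)}$ be
the norm of entrywise multiplication by $k$ on the Schatten class of $I\times J$
matrices with operator entries. Thus
$\|k\|_{M(S_\infty)}=\|k\|_{M(\ell_2)}$.

We shall treat these norms together. Let $\|\cdot\|_M$ be any one of them, and
define its \emph{exponent} to be
\[ \gamma=1/\bar p\quad\text{for }M(\ell_p),\qquad
\gamma=\max(0,\,1/2-2/q)\quad\text{for }M(S_q). \]
We use the following standard properties.
\begin{itemize}
\item[(M1)] The norm is submultiplicative for pointwise products, and is the
supremum of the norms of the finite submatrices.
\item[(M2)] We have $\|k\|_M\le\|k\|_{M(\ell_2)}$. In particular, a positive
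definite kernel with ones on the diagonal has norm one.
\item[(M3)] For any maps $\sigma,\sigma'$, the kernel
$(x,y)\mapsto k(\sigma(x),\sigma'(y))$ has norm at most $\|k\|_M$.
\item[(M4)] The norm of a block diagonal kernel is the supremum of the norms of
its blocks.
\end{itemize}
The case $q=4$ of the next lemma is familiar from the theory of non-commutative
$\Lambda(q)$-sets, see \cite{Har}.

\begin{lemma}\label{sparse}
Suppose that $|k|\le1$, that $k$ has at most $r\ge1$ non-zero entries in each
row and each column, and that no $2\times2$ submatrix of $k$ has four non-zero
entries. Then $\|k\|_M\le2r^\gamma$.
\end{lemma}
\begin{proof}
The factorisations $k(x,y)=\ip{\delta_x}{k(\cdot,y)}=\ip{k(x,\cdot)}{\delta_y}$
show that $\|k\|_{M(\ell_p)}\le r^{1/\bar p}$. In particular,
$\|k\|_{M(S_\infty)}\le r^{1/2}$. Clearly $\|k\|_{M(S_2)}\le1$, so by
interpolation it remains to treat $q=4$. Let $a=(a_{xy})$ have operator entries,
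and let $b_{xy}=k(x,y)a_{xy}$. In the expansion
$\|b\|_4^4=\sum\Tr(b_{xy}b_{x'y}^*b_{x'y'}b_{xy'}^*)$, only terms with $x=x'$ or
$y=y'$ survive, and those with both are non-negative. Hence
\[ \|b\|_4^4\le\sum_x\Big\|\sum_yb_{xy}b_{xy}^*\Big\|_2^2
+\sum_y\Big\|\sum_xb_{xy}^*b_{xy}\Big\|_2^2
\le\|aa^*\|_2^2+\|a^*a\|_2^2=2\|a\|_4^4. \qedhere \]
\end{proof}

We identify a function $u$ on $G$ with the invariant kernel
$(x,y)\mapsto u(x^{-1}y)$. By \cite[Section~8]{Daws}, the space
$\mc M_{cb}(A_p(G))$ of $p$-completely bounded multipliers of $A_p(G)$ consists
of those $u$ with $\|u\|_{M(\ell_p)}<\infty$, and this is its norm. Let $Q_p(G)$
be the closure of $\ell_1(G)$ in the dual of $\mc M_{cb}(A_p(G))$. We recall the
following from \cite{ALR}.

\begin{definition}
The group $G$ is \emph{$p$-weakly amenable with constant $C$} if $A_p(G)$ has an
approximate identity bounded by $C$ in $\mc M_{cb}(A_p(G))$. It has the
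\emph{$p$-AP} if there is a net $(u_\alpha)$ in $A_p(G)$ with
$\ip{u_\alpha}{f}\to\ip1f$ for all $f\in Q_p(G)$.
\end{definition}

The first property implies the second. Finitely supported functions are dense in
$A_p(G)$, so a net of them which is bounded in $\mc M_{cb}(A_p(G))$, and tends
pointwise to $1$, is an approximate identity.

\section{Square complexes}

Let $X$ be a CAT(0) square complex with countable vertex set $V$. We do not
assume that $X$ is locally finite. Let $d$ be the graph metric on $V$, let
$B(o,R)$ be the closed ball, and let $[x,y]$ be the set of vertices on geodesics
from $x$ to $y$. Let $\mc H(x,y)$ be the set of hyperplanes separating $x$ from
$y$. We need the following standard facts, see \cite{Sag} and \cite{BCGNW}.
\begin{itemize}
\item[(X1)] We have $d(x,y)=|\mc H(x,y)|$, and $\mc H(x,y)$ is the symmetric
difference of $\mc H(o,x)$ and $\mc H(o,y)$. The intervals $[x,y]$, $[y,z]$ and
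$[z,x]$ have exactly one common vertex, the \emph{median}.
\item[(X2)] Each interval embeds isometrically in $\mathbb Z^2$, and so has at
most $4j+1$ vertices at distance $j$ from an endpoint. A non-empty convex set
$W\subseteq V$ has a unique vertex nearest to $o$, and this lies in $[o,x]$ for
each $x\in W$.
\item[(X3)] Any two edges at a vertex $v$ which lead towards $o$ are adjacent in
the link of $v$. There are hence at most two such edges.
\item[(X4)] A hyperplane $H$ is a tree, whose vertices are the edges of $X$ dual
to $H$, and whose edges are the squares through which $H$ passes. A hyperplane
which crosses $H$ does so in exactly one square. For $x\in V$, there is a unique
edge $e(H,x)$ dual to $H$ and nearest to $x$. It lies on the same side as $x$ of
every hyperplane crossing $H$.
\end{itemize}
For any numbers $c_H\in[0,1]$, the kernel $\prod_{H\in\mc H(x,y)}c_H$ is a
product of positive definite kernels, and so is positive definite. In
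particular, this applies to $\rho^{d}$ for $0<\rho<1$.

The last two parts of the following lemma are due to Mizuta \cite{Miz}, see also
\cite{GH}. We include the short proof available in dimension two.

\begin{lemma}\label{radial}
\begin{enumerate}
\item For $m\in V$, the kernel $b_m(x,y)=\one[m\in[x,y]]$ satisfies
$\|b_m\|_{M(\ell_2)}\le16$.
\item The kernel $\chi_j=\one[d=j]$ satisfies
$\|\chi_j\|_{M(\ell_2)}\le64(j+1)^2$.
\item Given $j_0$ and $\eta>0$, there are $\rho$ and $R$ such that
$\theta=\rho^d\one[d\le R]$ satisfies $\|\theta\|_{M(\ell_2)}\le1+\eta$, and
$1-\eta\le\theta\le1$ wherever $d\le j_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $m\in[x,y]$ if and only if no edge at $m$ leads towards both $x$ and
$y$. List the edges at $m$ leading towards $x$ as $e_1(x),e_2(x)$, padding with
a dummy symbol. List $e_1'(y),e_2'(y)$ similarly, with a different dummy symbol.
Then $b_m(x,y)=\prod_{i,j}(1-\one[e_i(x)=e_j'(y)])$, which gives (1).

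Fix $o\in V$. Sorting pairs by the median of $o$, $x$ and $y$, we see that
$\chi_j(x,y)$ equals
\[ \sum_{i=0}^j\sum_{m\in V}\one\big[m\in[o,x],\,d(m,x)=i\big]\ b_m(x,y)\
\one\big[m\in[o,y],\,d(m,y)=j-i\big]. \]
For fixed $i$, each row and each column involves at most $4j+1$ vertices $m$.
Taking the direct sum of factorisations of the $b_m$, we see that the inner sum
has norm at most $16(4j+1)$. This gives (2). For (3), choose $\rho$ close to
$1$, and then $R$ large, noting that $\theta=\rho^d-\sum_{j>R}\rho^j\chi_j$.
\end{proof}

We next show that, for kernels supported near the diagonal, the multiplier norm
can be computed on balls.

\begin{lemma}\label{localise}
Given $R$ and $\eta>0$, there is $R'$ such that every kernel $k$ on $V$ which
vanishes where $d>R$ satisfies
\[ \|k\|_M\le(1+\eta)\sup_{o\in V}\big\|k|_{B(o,R')\times B(o,R')}\big\|_M. \]
\end{lemma}
\begin{proof}
Denote the supremum by $L$, and let $\eta'>0$. By Lemma~\ref{radial}, we can
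choose $\rho<1$ such that $(1-\rho^d)\one[d\le R]$ has norm at most $\eta'$.

Mark each hyperplane, independently, with probability $1-\rho$. Write $x\sim y$
if no marked hyperplane separates $x$ from $y$, an event of probability
$\rho^{d(x,y)}$. The equivalence classes are convex. Fix $o\in V$, and let
$v(x)$ be the vertex nearest to $o$ in the class of $x$. If $d(x,v(x))>R'$, then
some vertex of $[o,x]$ at distance $R'$ from $x$ is equivalent to $x$. This has
probability at most $(4R'+1)\rho^{R'}$. Define
\[ w(x,y)=\mathbb P\big(v(x)=v(y),\ d(x,v(x))\le R',\ d(y,v(y))\le R'\big). \]
Now $\rho^d$ is the Gram kernel of the random unit vectors
$\delta_{v(x)}\in\ell_2(V)$, and $w$ is that of the same vectors multiplied by
$\one[d(x,v(x))\le R']$. Thus
\[ \|\rho^d-w\|_M\le2\big((4R'+1)\rho^{R'}\big)^{1/2}\le\eta' \]
if $R'$ is large. The kernel $wk$ is an average of block diagonal kernels, each
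block being a restriction of $k$ to a subset of a ball of radius $R'$. So
$\|wk\|_M\le L$. Finally,
\[ k=wk+(\rho^d-w)k+(1-\rho^d)\one[d\le R]\,k. \]
On each finite subset of $V$, this gives $\|k\|_M\le L+2\eta'\|k\|_M$. The
result follows on choosing $\eta'$ small.
\end{proof}

\section{The groups}\label{groups}

We begin with the graphs from which our groups are assembled.

\begin{lemma}\label{graphs}
Let $r=3^j$, where $j\ge7$ is odd. There is a bipartite graph $\Gamma_r$, of
girth at least six and with $r^2$ vertices on each side, whose edges are divided
into \emph{lower} and \emph{upper} edges as follows. The lower edges form a
connected $r/9$-regular spanning subgraph, and the upper edges form an
$r/3$-regular spanning subgraph. If $A^-$ and $A^+$ are their bipartite
adjacency matrices, then $\Delta=\frac9rA^--\frac3rA^+$ satisfies
\begin{equation}\label{gap}
\|\Delta\|_{\mc B(\ell_p)}\le48\,r^{-1/\bar p},\qquad
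\|\Delta\|_{S_q}\le48\,r^{2/q-1/2}\qquad(1<p<\infty,\ 2\le q<\infty).
\end{equation}
\end{lemma}
\begin{proof}
Let $W^-$ and $W^+$ be disjoint affine $\mathbb F_3$-subspaces of $\mathbb F_r$,
of codimensions $2$ and $1$ respectively. As $j$ is odd, $t\mapsto t^5$ permutes
$\mathbb F_r$. So the sets $D^\pm=\{t:t^5\in W^\pm\}$ have $|D^-|=r/9$ and
$|D^+|=r/3$. Let each side of $\Gamma_r$ be a copy of $\mathbb F_r^2$. Join $a$
on the first side to $a+(t,t^2)$ on the second, by a lower edge if $t\in D^-$,
and by an upper edge if $t\in D^+$. For $t\ne s$, the pair $(t-s,t^2-s^2)$
determines $t$ and $s$, so there are no $4$-cycles.

Let $\psi$ be a non-trivial additive character of $\mathbb F_r$. The indicator
of $W^\pm$ is an absolutely convex combination of the characters
$t\mapsto\psi(\xi t)$. Weil's bound states that
$|\sum_t\psi(P(t))|\le(n-1)\sqrt r$ for a polynomial $P$ whose degree $n$ is
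prime to $3$. It follows that
\[ \Big|\sum_{t\in D^\pm}\psi(\alpha t+\beta t^2)\Big|\le4\sqrt r
\qquad\big((\alpha,\beta)\ne(0,0)\big). \]
These sums are the non-trivial eigenvalues of the convolution operators $A^\pm$.
As $4\sqrt r<r/9$, the lower graph is connected. As $\Delta$ annihilates the
constants, it has norm at most $48r^{-1/2}$ on $\ell_2$. It has norm at most $2$
on $\ell_1$ and $\ell_\infty$, and rank at most $r^2$, so \eqref{gap} follows.
\end{proof}

Call a sequence $(r_N)_{N\ge0}$ \emph{admissible} if it is non-decreasing, each
$r_N$ is as in Lemma~\ref{graphs}, and $\log r_N=o(N)$. Fix such a sequence, and
an integer $K$ with $3^{N+K}>4r_N^{15}$ for all $N$. Set $h_N=r_N^3/9$, so that
$\Gamma_{r_N}$ has $h_N$ lower edges and $3h_N$ upper edges.

\begin{lemma}\label{layers}
There is a graph $\Theta$ of girth at least six, whose vertices are divided into
levels $N=0,1,\ldots$, with the following properties. Level $N$ has
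$3^{N+K}/h_N$ vertices, and all edges join consecutive levels. Each vertex of
level $N$ has $3h_N$ edges to level $N+1$ and, if $N\ge1$, has $h_N$ edges to
level $N-1$.
\end{lemma}
\begin{proof}
We use the usual switching argument. Suppose that the graph has been constructed
up to level $N-1$. The degrees require $3^{N+K}$ new edges, whether counted from
level $N-1$ or from level $N$. Insert these in any way, allowing repeated edges.
All degrees are at most $r_N^3$. By the choice of $K$, for each new edge $uv$
there is a new edge $u'v'$ at distance greater than $4$ from it, where $u$ and
$u'$ have level $N-1$. We may replace these two edges by $uv'$ and $u'v$ without
changing any degree, and neither replacement is a repeated edge. So we can first
remove all repetitions.

Once this is done, a switch creates no $4$-cycle. Indeed, a $4$-cycle containing
just one of the replacements would give a path of length three between distant
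vertices. One containing both would have to contain the deleted edges. We can
thus remove all $4$-cycles in turn. As the graph is bipartite, this completes
the induction.
\end{proof}

We call the vertices of $\Theta$ \emph{centres}, and write $E_N$ for the set of
edges between levels $N-1$ and $N$. To each centre $C$ of level $N$ attach a
copy $\Gamma_C$ of $\Gamma_{r_N}$. Fix a bijection from the edges of $E_{N+1}$
at $C$ to the upper edges of $\Gamma_C$. If $N\ge1$, also fix a bijection from
the edges of $E_N$ at $C$ to the lower edges of $\Gamma_C$.

Define a square complex $Y$ as follows. Its vertices are the centres, together
with one further vertex $*$. For each centre $C$ and each vertex $a$ of
$\Gamma_C$, there is an edge $(C,a)$ from $*$ to $C$. Let $s\in E_N$ join $C$ to
$C'$, and correspond to the edges $ab$ of $\Gamma_C$ and $a'b'$ of
$\Gamma_{C'}$, where $a$ and $a'$ are on the first side. We attach a square
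along the loop
\[ (C,a)\,(C,b)^{-1}\,(C',b')\,(C',a')^{-1}. \]
Let $G=\pi_1(Y,*)$. We call this \emph{the group of the sequence $(r_N)$}; the
choices made will not matter. The square just described gives the relation
\[ g_s:=(C,a)(C,b)^{-1}=(C',a')(C',b')^{-1}. \]
Let $X$ be the universal cover of $Y$. Then $G$ acts freely on $X$, and we
identify $G$ with the set of vertices lying over $*$. Give the lifts of $(C,a)$
the level of $C$, and give level $N$ to the squares coming from $E_N$.

\begin{proposition}\label{geometry}
The group $G$ is finitely generated, and $X$ is a CAT(0) square complex with the
following properties.
\begin{enumerate}
\item Every link has girth at least six.
\item Each vertex meets only finitely many edges of each level.
\item Opposite sides of a square of level $N$ have levels $N-1$ and $N$.
\item The squares of level $N$ span a subgraph of degree at most $r_N$ in each
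link.
\end{enumerate}
\end{proposition}
\begin{proof}
The link of a centre $C$ is a subgraph of $\Gamma_C$. The link of $*$ has
vertices $(C,a)$, and its edges at $(C,a)$ correspond to distinct edges of
$\Gamma_C$ at $a$. So $(C,a)\mapsto C$ defines a locally injective map from this
link to $\Theta$. This proves (1) and (4), and $X$ is CAT(0) by Gromov's link
condition. Parts (2) and (3) are immediate.

The loops $(C,a)(C,b)^{-1}$ generate $G$. Suppose that $C$ has level $N\ge1$. As
the lower graph of $\Gamma_C$ is connected, such a loop is a word in the
elements $g_s$ with $s\in E_N$. These are also represented by loops through
centres of level $N-1$. So the finitely many loops through centres of level $0$
generate $G$.
\end{proof}

For $N\ge1$, let $f_N=|E_N|^{-1}\sum_{s\in E_N}\delta_{g_s}$, a probability
measure on $G$. For $s\in E_N$, the interval $[1,g_s]$ is a square of level $N$.
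The measures $f_N$ therefore have disjoint supports, and so
\begin{equation}\label{vanish}
\ip1{f_N}=1,\qquad\lim_N\ip u{f_N}=0\qquad(u\in c_0(G)).
\end{equation}
For a centre $C$, choose a lift to $X$, and let $x^C_a\in G$ be its neighbour
along the lift of $(C,a)$. Then $(x_a^C)^{-1}x_b^C=(C,a)(C,b)^{-1}$. Each
element of $E_N$ gives a lower edge, and each element of $E_{N+1}$ an upper
edge, for exactly one centre of level $N$. Hence, for any function $u$ on $G$,
\begin{equation}\label{step}
\ip u{f_N-f_{N+1}}=\operatorname*{Average}_{C\text{ of level }N}\
r_N^{-2}\sum_{a,b}\Delta_{ab}\,u\big((x_a^C)^{-1}x_b^C\big),
\end{equation}
where $\Delta$ is the matrix of Lemma~\ref{graphs} for $r=r_N$.

\section{An invariant kernel}

Fix one of the norms $\|\cdot\|_M$, with exponent $\gamma$. For
$0<\epsilon\le1$, a \emph{cut-off of slope $\epsilon$} is a sequence
$c=(c_N)_{N\ge0}$ in $[0,1]$ which is eventually zero, and satisfies
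\[ |c_N-c_{N-1}|\le\epsilon\,r_N^{-\gamma}\qquad(N\ge1). \]
If $\sum_Nr_N^{-\gamma}=\infty$, then for any $\epsilon$ and $N_0$ there is such
a cut-off with $c_N=1$ for $N\le N_0$.

Let $c(H,x)=c_N$, where $N$ is the level of the edge $e(H,x)$, and define
\[ \phi_c(x,y)=\prod_{H\in\mc H(x,y)}c(H,x)\qquad(x,y\in V). \]
This kernel is $G$-invariant. For given $x$ and $y$, it equals $1$ as soon as
$c$ equals $1$ on a long enough initial segment.

\begin{lemma}\label{finite}
For each $R$, there are only finitely many $g\in G$ with $d(1,g)\le R$ and
$\phi_c(1,g)\ne0$.
\end{lemma}
\begin{proof}
Suppose that $c_N=0$ for $N>N_1$, and let $g$ be as stated. An edge on a
geodesic from $1$ to $g$ is dual to some $H\in\mc H(1,g)$. By (X4), it is joined
to $e(H,1)$ by at most $R$ squares along $H$, and so has level at most $N_1+R$.
Now apply Proposition~\ref{geometry}(2).
\end{proof}

If $c(H,x)$ did not depend on $x$, then $\phi_c$ would be positive definite. The
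dependence on $x$ comes only from crossings of hyperplanes, and the next lemma
shows that it costs little.

\begin{lemma}\label{crossing}
Let $k$ be a kernel on the set of hyperplanes. Suppose that $k(H,H')=0$ unless
$H$ and $H'$ cross, and that $|k(H,H')|\le\epsilon r_N^{-\gamma}$ if they cross
in a square of level $N$. Then $\|k\|_M\le7\epsilon$.
\end{lemma}
\begin{proof}
Fix $o\in V$, and call an edge at a vertex \emph{descending} if it leads towards
$o$. Let $H$ and $H'$ cross in a square whose corner nearest to $o$ is $v$. Let
$e$ and $e'$ be the sides at $v$ dual to $H$ and $H'$. They are adjacent in the
link of $v$, and neither is descending.

Suppose that $e\ne e(H,o)$. By (X4), the first square on the path in $H$ from
$e$ to $e(H,o)$ has a descending side at $v$. So $e$ is adjacent, in the link,
to a descending edge $f$. If also $e'\ne e(H',o)$, then $e'$ is adjacent to a
descending edge $f'$. By (X3), $f$ and $f'$ are equal or adjacent, and we obtain
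a cycle of length three or four in the link. This is impossible. We may hence
write $k=k_1+k_2+k_3$, according to the following three cases.

For $k_1$, we have $e'=e(H',o)$ but $e\ne e(H,o)$. Here $H'$ determines $e'$ and
$v$, and $e$ is a common neighbour of $e'$ and a descending edge. There are at
most two descending edges, and two vertices of the link have at most one common
neighbour. So each column of $k_1$ has at most two non-zero entries, and
$\|k_1\|_M\le\sqrt2\,\epsilon$ by (M2). For $k_2$, the roles of $H$ and $H'$ are
reversed, and the same bound holds.

For $k_3$, we have $e=e(H,o)$ and $e'=e(H',o)$. Partition the hyperplanes $H$
according to the endpoint of $e(H,o)$ nearer to $o$. Then $k_3$ is block
diagonal, and the block at $v$ is supported on the edges of the link of $v$.
Split $k_3$ into two parts, according to the parity of the level of the square.
Squares whose levels differ by at least two share no side. So each part is block
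diagonal, each block being supported on the link edges at one vertex which come
from one level $N$. By Proposition~\ref{geometry} and Lemma~\ref{sparse}, such a
block has norm at most $2r_N^\gamma\cdot\epsilon r_N^{-\gamma}$. Thus
$\|k_3\|_M\le4\epsilon$, and the result follows.
\end{proof}

\begin{proposition}\label{local}
For each $R$ there is a constant $C_R$ such that, for every cut-off $c$ of slope
$\epsilon$ and every $o\in V$,
\[ \big\|\phi_c|_{B(o,R)\times B(o,R)}\big\|_M\le1+C_R\,\epsilon. \]
\end{proposition}
\begin{proof}
All kernels on $V$ are restricted to $B(o,R)$ in this proof. We compare $\phi_c$
with the positive definite kernel
\[ \kappa(x,y)=\prod_{H\in\mc H(x,y)}c(H,o), \]
which has norm one.

Suppose that $H$ and $H'$ cross, so that their common square has two sides dual
to $H$. Let $\nabla(H,H')=c_n-c_{n'}$, where $n$ is the level of the side
separated from $o$ by $H'$, and $n'$ is the level of the other. Let
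$\nabla(H,H')=0$ if they do not cross. Summing along the path in $H$ from
$e(H,o)$ to $e(H,x)$, we find from (X4) that
\begin{equation}\label{telescope}
c(H,x)-c(H,o)=\sum_{H'\in\mc H(o,x)}\nabla(H,H').
\end{equation}
Lemma~\ref{crossing} applies to $\nabla$ and to its transpose.

For $x\in B(o,R)$, list $\mc H(o,x)$ as $H_1(x),\ldots,H_R(x)$. If necessary,
pad the list with a dummy symbol, at which $c$ is $1$ and $\nabla$ is $0$. Set
\[ s_i(x,y)=1-\sum_j\one[H_i(x)=H_j(y)],\qquad
t_j(x,y)=1-\sum_i\one[H_i(x)=H_j(y)]. \]
These kernels have norm at most $R+1$. By (X1),
\[ \phi_c(x,y)=\prod_{i=1}^R\Big(1-s_i(x,y)\big(1-c(H_i(x),x)\big)\Big)
\prod_{j=1}^R\Big(1-t_j(x,y)\big(1-c(H_j(y),x)\big)\Big). \]
The same formula gives $\kappa$, if the second argument of $c$ is replaced
throughout by $o$. Each of the $2R$ factors of $\kappa$ has norm at most $R+2$.

By \eqref{telescope}, the difference $c(H_i(x),x)-c(H_i(x),o)$ is a function of
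$x$ alone, bounded by $R\epsilon$. Also,
\[ c(H_j(y),x)-c(H_j(y),o)=\sum_{i=1}^R\nabla\big(H_j(y),H_i(x)\big), \]
which has norm at most $7R\epsilon$, by Lemma~\ref{crossing} and (M3). So
corresponding factors of $\phi_c$ and $\kappa$ differ by at most
$7R(R+1)\epsilon$ in norm. As $\epsilon\le1$, it follows from (M1) that
$\|\phi_c-\kappa\|_M\le C_R\epsilon$.
\end{proof}

\section{Fig\`a-Talamanca-Herz algebras}

We can now prove our first main result.

\begin{theorem}\label{thmA}
Let $G$ be the group of an admissible sequence $(r_N)$, and let $1<p<\infty$.
Then the following are equivalent:
\begin{enumerate}
\item $\sum_Nr_N^{-1/\bar p}=\infty$;
\item $G$ is $p$-weakly amenable with constant $1$;
\item $G$ has the $p$-AP.
\end{enumerate}
\end{theorem}
\begin{proof}
We use the norm of $M(\ell_p)$, so that $\gamma=1/\bar p$. Suppose that (1)
holds, and let $F\subseteq G$ be finite and $\eta>0$. By Lemma~\ref{radial},
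choose $\theta=\rho^d\one[d\le R]$ of norm at most $1+\eta$, with
$\theta(1,g)\ge1-\eta$ for $g\in F$. Let $R'$ be given by Lemma~\ref{localise},
and choose $\epsilon$ with $C_{R'}\epsilon\le\eta$. By (1), there is a cut-off
$c$ of slope $\epsilon$ with $\phi_c(1,g)=1$ for $g\in F$. Lemma~\ref{localise}
and Proposition~\ref{local} show that
\[ \|\theta\phi_c\|_{M(\ell_p)}\le(1+\eta)^3. \]
Thus $u(g)=(1+\eta)^{-3}\theta(1,g)\phi_c(1,g)$ lies in the unit ball of
$\mc M_{cb}(A_p(G))$. It is finitely supported, by Lemma~\ref{finite}, and it is
close to $1$ on $F$ when $\eta$ is small. So (2) holds. We have already noted
that (2) implies (3).

Suppose now that (1) fails, and let $u\in\mc M_{cb}(A_p(G))$. The expression
averaged in \eqref{step} is obtained by applying a Schur multiplier, of norm at
most $\|u\|_{M(\ell_p)}$, to $\Delta$, and then evaluating at the constant unit
vectors of $\ell_p$ and $\ell_{p'}$. By \eqref{gap},
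\[ |\ip u{f_N-f_{N+1}}|\le48\,r_N^{-1/\bar p}\,\|u\|_{M(\ell_p)}. \]
So $(f_N)$ converges in $Q_p(G)$, say to $f$. By \eqref{vanish}, $f$ annihilates
$A_p(G)\subseteq c_0(G)$, while $\ip1f=1$. Hence (3) fails.
\end{proof}

By Vergara's results, the set of $p\ge2$ for which a given group has the $p$-AP
is either empty or a half-line. We see that there is no other restriction.

\begin{corollary}\label{corA}
Let $2\le p_0<\infty$. There is a finitely generated group which has the $p$-AP
exactly when $\bar p\ge p_0$, and another which has the $p$-AP exactly when
$\bar p>p_0$. For these values of $p$, the groups are $p$-weakly amenable with
constant $1$. In particular, there is a finitely generated group which is
$p$-weakly amenable for all $p\ne2$, but does not have the AP.
\end{corollary}
\begin{proof}
Choose admissible sequences with $r_N\asymp N^{p_0}$, and with
$r_N\asymp(N\log^2N)^{p_0}$, respectively. For the last claim, take the second
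sequence with $p_0=2$.
\end{proof}

\section{Non-commutative $L_q$ spaces}

We give $L_q(VN(G))$ its usual operator space structure, and refer to
\cite{PisLp} for details. An operator space $E$ has the \emph{OAP} if there is a
net $(w_\alpha)$ of finite-rank maps on $E$ such that $I\otimes w_\alpha$ tends
to the identity, pointwise in norm, on $\mc K(\ell_2)\otimes_{\min}E$. It has
the \emph{completely contractive approximation property}, or CCAP, if the
identity on $E$ is a point-norm limit of finite-rank complete contractions. The
CCAP implies the OAP.

Let $\mc L_q=L_q(\mc B(\ell_2)\bar\otimes VN(G))$, and denote the trace by
$\tau$. We need two facts from \cite[Theorem~1.5 and Lemma~1.7]{PisLp}. Firstly,
the completely bounded norm of a map $w$ on $L_q(VN(G))$ is the norm of
$I\otimes w$ on $\mc L_q$. Secondly, each element of $\mc L_q$ has the form
$aTb$, where $a,b\in S_{2q}$ and $T\in\mc K(\ell_2)\otimes_{\min}L_q(VN(G))$.

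An element $T\in\mc L_q$ has a Fourier series $\sum_gT_g\otimes\lambda(g)$, and
its \emph{support} is the set of $g$ with $T_g\ne0$. Finitely supported elements
are dense for $q<\infty$. We identify $T$ with the matrix
$T(x,y)=T_{x^{-1}y}$; this respects products and adjoints, and is isometric when
$q=\infty$. For a function $u$ on $G$, let $M_u$ be the map which multiplies
$T_g$ by $u(g)$, and let $\|u\|_{(q)}$ be its norm on $\mc L_q$. By
interpolation, $\|u\|_{(q)}\le\|u\|_{M(\ell_2)}$, and by duality,
$\|u\|_{(q)}=\|u\|_{(q')}$ if $u$ is real.

Bounds for Schur multipliers do not in general transfer to Fourier multipliers,
see \cite{GPPW}. We shall show that they do transfer for elements of bounded
length in $X$. The argument is a version for medians of the Khintchine
inequalities for free groups in \cite{Buch} and \cite{PP}.

\begin{proposition}\label{transfer}
Let $2\le q<\infty$. For each $R$ there is a constant $C'_R$ such that, if $u$
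is finitely supported and $u(g)=0$ whenever $d(1,g)>R$, then
\[ \|u\|_{(q)}\le C_R'\sup_{m\in V}
\big\|u|_{(G\cap B(m,R))\times(G\cap B(m,R))}\big\|_{M(S_q)}. \]
\end{proposition}
\begin{proof}
Let $V_0$ be a set of representatives for the $G$-orbits in $V$. For $m\in V_0$,
define a matrix
\[ T^m(x,y)=\one[d(m,x)\le R]\ \one[m\in[x,y]]\ T(x,y)\qquad(x,y\in G). \]
Let $\Phi(T)=\bigoplus_{m\in V_0}T^m$, and measure this in the Schatten norms.
We claim that, for a constant $C$ depending only on $R$,
\begin{equation}\label{lower}
\|\Phi(T)\|_s\le C\|T\|_s\qquad(2\le s\le\infty).
\end{equation}
For $s=\infty$, this follows from Lemma~\ref{radial}(1). For $s=2$, as $G$ acts
freely on $V$,
\[ \|\Phi(T)\|_2^2=\sum_g\big|[1,g]\cap B(1,R)\big|\,\|T_g\|_2^2, \]
and these cardinalities are bounded, by (X2). The claim follows by
interpolation.

Now suppose that $T$ is finitely supported in $B(1,R)$, and let $A$ and $B$ be
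finitely supported elements of $\mc L_{2q'}$. Then $\tau(TAB)$ is the sum of
$\Tr(T(x,y)A(y,z)B(z,x))$ over the $G$-orbits of triples $(x,y,z)\in G^3$. Each
orbit contains exactly one triple whose median $m$ lies in $V_0$. If
$T(x,y)\ne0$, then $m$ is within $R$ of both $x$ and $y$. As the median is the
unique vertex lying in all three intervals, we obtain
\[ \tau(TAB)=\sum_{m\in V_0}\Tr\big(T^m\,A^m\,((B^*)^m)^*\big). \]
By H\"older's inequality and \eqref{lower},
$|\tau(TAB)|\le C^2\|\Phi(T)\|_q\|A\|_{2q'}\|B\|_{2q'}$. Every element of the
unit ball of $\mc L_{q'}$ is a product of two elements of the unit ball of
$\mc L_{2q'}$. Hence
\begin{equation}\label{upper}
\|T\|_q\le C^2\|\Phi(T)\|_q.
\end{equation}

Finally, let $T\in\mc L_q$ be arbitrary. Then $(M_uT)^m$ is the entrywise
product of $u$ with the compression of $T^m$ to $G\cap B(m,R)$. Apply
\eqref{upper} to $M_uT$, and then \eqref{lower} to $T$.
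\end{proof}

The constant here depends on $R$. We shall remove this dependence by a form of
Grothendieck's argument that a reflexive space with the approximation property
has the metric approximation property; compare \cite{JR}. Consider the following
condition.
\begin{itemize}
\item[$(\mathrm N_q)$] For each finite $F\subseteq G$ and $\eta>0$, there is a
finite $F'\subseteq G$ such that, for every $T\in\mc L_q$ supported in $F$, some
$Z$ in the unit ball of $\mc L_{q'}$, supported in $F'$, satisfies
$|\tau(TZ)|\ge(1-\eta)\|T\|_q$.
\end{itemize}

\begin{lemma}\label{convex}
Let $2\le q<\infty$, and suppose that $(\mathrm N_q)$ holds. Let $(u_j)$ be a
sequence of finitely supported functions, bounded for $\|\cdot\|_{(q)}$, which
converges pointwise to $\theta$. Then, for each $\eta>0$, some convex
combination $u$ of the $u_j$ satisfies $\|u\|_{(q)}\le\|\theta\|_{(q)}+\eta$.
\end{lemma}
\begin{proof}
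Suppose not, and set $a=\|\theta\|_{(q)}+\eta$. For each $i$, the set
\[ \big\{\big(\operatorname{Re}\tau(M_{u_j}(T)Z)\big)_{j\le i}:
\|T\|_q\le1,\ \|Z\|_{q'}\le1\big\}\subseteq\mathbb R^i \]
is convex, as we may take weighted direct sums of the coefficients. By the
separation theorem, it contains a point with all coordinates at least $a$. Let
$T_i$ and $Z_i$ give such a point.

Let $T=(T_i)$ in an ultrapower of $\mc L_q$ along a non-principal ultrafilter.
The multipliers act coordinatewise, and $\|M_wT\|\ge a$ for each convex
combination $w$ of the $u_j$. The ultrapower is reflexive. So there are convex
combinations $w_l$ of $\{u_j:j\ge l\}$ such that $(M_{w_l}T)$ converges in norm.
Fix $l$ with $\|M_{w_k}T-M_{w_l}T\|\le\eta/3$ for all $k\ge l$.

By $(\mathrm N_q)$, there are $Z_i'$ in the unit ball of $\mc L_{q'}$, all
supported in one finite set, with
$\lim_i|\tau(M_{w_l}(T_i)Z_i')|\ge a-\eta/3$, the limit being along the
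ultrafilter. Hence
\[ \lim_i|\tau(M_{w_k}(T_i)Z_i')|\ge a-2\eta/3\qquad(k\ge l). \]
Only finitely many values of $w_k$ enter this expression, and $w_k\to\theta$
pointwise. It follows that $\|\theta\|_{(q)}\ge a-2\eta/3$, a contradiction.
\end{proof}

\begin{theorem}\label{thmB}
Let $G$ be the group of an admissible sequence $(r_N)$, and let $1<q<\infty$.
Then the following are equivalent:
\begin{enumerate}
\item $\sum_Nr_N^{2/\bar q-1/2}=\infty$;
\item $L_q(VN(G))$ has the CCAP, implemented by finitely supported Fourier
multipliers;
\item $L_q(VN(G))$ has the OAP.
\end{enumerate}
\end{theorem}
\begin{proof}
We first show that (1) implies (2) when $q\ge2$ and $(\mathrm N_q)$ holds. We
use the norm of $M(S_q)$, for which (1) is equivalent to
$\sum_Nr_N^{-\gamma}=\infty$. Let $F\subseteq G$ be finite and $\eta>0$, and
choose $\theta$ and $R$ as in the proof of Theorem~\ref{thmA}. Choose cut-offs
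$c^{(j)}$ of slope $1$ which equal $1$ on longer and longer initial segments,
and let $u_j(g)=\theta(1,g)\phi_{c^{(j)}}(1,g)$. We may suppose that each $u_j$
agrees with $\theta$ on $F$. These functions are finitely supported, and
converge pointwise to $\theta$. By Propositions~\ref{local} and~\ref{transfer},
they are bounded for $\|\cdot\|_{(q)}$. Lemma~\ref{convex} gives a finitely
supported real function $u$ with
\begin{equation}\label{good}
\|u\|_{(q)}\le1+2\eta,\qquad|1-u|\le\eta\text{ on }F.
\end{equation}
Normalising these functions, we obtain (2).

We now verify $(\mathrm N_q)$ for all $2\le q<\infty$. For $q=4$, we may take
$Z$ to be a multiple of $T^*TT^*$. As (1) always holds for $q=4$, we obtain
functions satisfying \eqref{good} for $q=4$. By interpolation, they satisfy it
for $2\le q\le4$. Applying the adjoint of $M_u$ to a norming functional for $T$,
and normalising, proves $(\mathrm N_q)$ in this range.

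Next, $(\mathrm N_s)$ implies $(\mathrm N_{2s})$. Indeed, let $T$ be a unit
vector in $\mc L_{2s}$ supported in $F$. Then $T^*T$ is a unit vector in
$\mc L_s$ supported in $F^{-1}F$. If $Z_1$ is given by $(\mathrm N_s)$ for
$T^*T$, then $Z=Z_1T^*$ lies in the unit ball of $\mc L_{(2s)'}$, is supported
in $F'F^{-1}$, and satisfies $\tau(TZ)=\tau(T^*TZ_1)$. Thus (1) implies (2) for
all $q\ge2$. As the multipliers are real, the case $q<2$ follows by duality.
That (2) implies (3) is clear.

Finally, suppose that (1) fails. For a completely bounded map $w$ on
$L_q(VN(G))$, let $u_w(g)=\tau(\lambda(g)^*w(\lambda(g)))$. Let $C$ be a centre
of level $N\ge1$, and write $x_a$ for $x_a^C$. Let $e_{ab}$ denote the matrix
units. If $q\ge2$, set
\[ T_C=\sum_{a,b}\Delta_{ab}\,e_{ab}\otimes\lambda(x_a^{-1}x_b),\qquad
Z_C=r_N^{-2}\sum_{a,b}e_{ba}\otimes\lambda(x_b^{-1}x_a). \]
If $q<2$, interchange the coefficients $\Delta_{ab}$ and $r_N^{-2}$. In either
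case, $\tau((I\otimes w)(T_C)Z_C)$ is the expression averaged in \eqref{step},
for $u=u_w$. Multiplying on each side by diagonal unitaries removes the group
elements from $T_C$ and $Z_C$. The constant matrix with entries $r_N^{-2}$ has
norm one in every Schatten class. So, by \eqref{gap},
\[ \|T_C\|_q\,\|Z_C\|_{q'}\le48\,r_N^{2/\bar q-1/2}. \]
These bounds are summable. Taking weighted direct sums, we find
$T\in\mc L_q$ and $Z\in\mc L_{q'}$, independent of $w$, such that
\[ \tau\big((I\otimes w)(T)Z\big)
=\ip{u_w}{f_1}-\sum_{N\ge1}\ip{u_w}{f_N-f_{N+1}}=\lim_N\ip{u_w}{f_N}. \]
If $w$ has finite rank, then $u_w\in c_0(G)$, so this quantity is $0$, by
\eqref{vanish}. If $w$ is the identity, it is $1$. However, for a net
$(w_\alpha)$ as in the definition of the OAP, the factorisation of elements of
$\mc L_q$ recalled above shows that $(I\otimes w_\alpha)(T)\to T$ in $\mc L_q$.
Hence (3) fails.
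\end{proof}

\begin{corollary}\label{corB}
For each $4\le q_0<\infty$, there is a finitely generated group $G$ such that
$L_q(VN(G))$ has the CCAP for $q_0'\le q\le q_0$, and fails the OAP for every
other $1<q<\infty$. The von Neumann algebras arising from different values of
$q_0$ are not isomorphic. There is also a finitely generated group without the
AP such that $L_q(VN(G))$ has the CCAP for all $1<q<\infty$.
\end{corollary}
\begin{proof}
For $q_0>4$, take $r_N\asymp N^\beta$, where $1/\beta=1/2-2/q_0$. For $q_0=4$,
take $r_N\asymp3^{\sqrt N}$. The operator space $L_q(VN(G))$ depends only on the
isomorphism class of $VN(G)$, which gives the second claim. For the last, take
$r_N\asymp(N\log^2N)^2$, and use Theorem~\ref{thmA} with $p=2$.
\end{proof}

\section{Conclusions}

The $p$-completely bounded multipliers of $A_p(G)$ give a scale of approximation
properties in which no two values of $\bar p$ are equivalent. Results proved
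under the $p$-AP therefore apply to more groups than their classical versions.
For example, Vergara \cite[Section~6]{Ver} shows that the $p$-AP implies that
$PM_p(G)=CONV_p(G)$. This equality thus holds for every $p$ for the last group
in Corollary~\ref{corA}, although that group fails the AP.

Our groups are torsion-free, and have a two-dimensional classifying space. As
they act freely on a finite-dimensional CAT(0) cube complex, they are exact, by
\cite{GN}. So an exact group can fail the AP for reasons which have nothing to
do with higher rank. There is no conflict with \cite{GH} and \cite{Miz}, as the
action on $X$ is free but not metrically proper.

The group in Corollary~\ref{corB} with $q_0=4$ has the OAP on precisely the
interval which \cite{LS} leaves undecided for $SL(3,\mathbb Z)$. Our method says
nothing about that group itself. Nor does it give a critical exponent $q_0<4$,
since the absence of $4$-cycles in the links forces the CCAP at $q=4$. It would
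be interesting to know whether every value between $2$ and $4$ also occurs.

\begin{thebibliography}{99}

\bibitem{ALR} G. An, J.-J. Lee, Z.-J. Ruan, On $p$-approximation properties for
$p$-operator spaces, \emph{J. Funct. Anal.} 259 (2010), 933--974.

\bibitem{BCGNW} J. Brodzki, S. Campbell, E. Guentner, G. Niblo, N. Wright,
Property A and CAT(0) cube complexes, \emph{J. Funct. Anal.} 256 (2009),
1408--1431.

\bibitem{Buch} A. Buchholz, Norm of convolution by operator-valued functions on
free groups, \emph{Proc. Amer. Math. Soc.} 127 (1999), 1671--1682.

\bibitem{Chung} Y. C. Chung, On some $p$-approximation properties of discrete
groups and $\ell^p$ uniform Roe algebras, arXiv:2606.27230.

\bibitem{CH} M. Cowling, U. Haagerup, Completely bounded multipliers of the
Fourier algebra of a simple Lie group of real rank one, \emph{Invent. Math.} 96
(1989), 507--549.

\bibitem{Daws} M. Daws, $p$-Operator spaces and Fig\`a-Talamanca-Herz algebras,
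\emph{J. Operator Theory} 63 (2010), 47--83.

\bibitem{DS} M. Daws, N. Spronk, On convoluters on $L^p$-spaces, \emph{Studia
Math.} 245 (2019), 15--31.

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia, S. Wang,
Radial Schur multipliers on trees and the failure of Fourier-Schur transference,
arXiv:2610.15881.

\bibitem{GH} E. Guentner, N. Higson, Weak amenability of CAT(0)-cubical groups,
\emph{Geom. Dedicata} 148 (2010), 137--156.

\bibitem{GN} E. Guentner, G. Niblo, Complexes and exactness of certain Artin
groups, \emph{Algebr. Geom. Topol.} 11 (2011), 1471--1495.

\bibitem{HK} U. Haagerup, J. Kraus, Approximation properties for group
C$^*$-algebras and group von Neumann algebras, \emph{Trans. Amer. Math. Soc.}
344 (1994), 667--699.

\bibitem{Har} A. Harcharras, Fourier analysis, Schur multipliers on $S^p$ and
non-commutative $\Lambda(p)$-sets, \emph{Studia Math.} 137 (1999), 203--260.

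\bibitem{JR} M. Junge, Z.-J. Ruan, Approximation properties for noncommutative
$L_p$-spaces associated with discrete groups, \emph{Duke Math. J.} 117 (2003),
313--341.

\bibitem{LS} V. Lafforgue, M. de la Salle, Noncommutative $L^p$-spaces without
the completely bounded approximation property, \emph{Duke Math. J.} 160 (2011),
71--116.

\bibitem{Miz} N. Mizuta, A Bo\.zejko--Picardello type inequality for
finite-dimensional CAT(0) cube complexes, \emph{J. Funct. Anal.} 254 (2008),
760--772.

\bibitem{PP} J. Parcet, G. Pisier, Non-commutative Khintchine type inequalities
associated with free groups, \emph{Indiana Univ. Math. J.} 54 (2005), 531--556.

\bibitem{PisLp} G. Pisier, Non-commutative vector valued $L_p$-spaces and
completely $p$-summing maps, \emph{Ast\'erisque} 247 (1998).

\bibitem{PisSim} G. Pisier, \emph{Similarity Problems and Completely Bounded
Maps}, Lecture Notes in Mathematics 1618, Springer, 2001.

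\bibitem{Sag} M. Sageev, Ends of group pairs and non-positively curved cube
complexes, \emph{Proc. London Math. Soc.} 71 (1995), 585--617.

\bibitem{Ver} I. Vergara, The $p$-approximation property for simple Lie groups
with finite center, \emph{J. Funct. Anal.} 273 (2017), 3463--3503.

\end{thebibliography}

\end{document}
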